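\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand{\hz}{\hat z}
\newcommand{\hu}{\hat u}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Relative equilibrium states and hidden phases in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Given an ergodic Markov random field on $\Z^d$ and a noisy memoryless observation of it which determines its law, we ask whether conditioning on the observation can create new phases. For $d=1$ the class degree bound on relative equilibrium states says that it cannot. We prove that it cannot for $d=2$, which settles the conditional mixing conjecture of Rebeschini and van Handel for translation invariant fields. For every $d\ge3$ we prove that it can: there is a field conjugate to a Bernoulli shift whose conditional law has a continuum of phases and whose conditional entropy jumps when the channel is perturbed. The example is a localization transition, between dimensions two and three, for kernels of random band matrices over $\F_2$.
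\end{abstract}
\maketitle

\section{Introduction}

A one-dimensional mixing shift of finite type has a single equilibrium state for every sufficiently regular potential. Uniqueness can be lost when the competing measures are required to have a prescribed image $\nu$ under a factor code, but only in a limited way. Petersen, Quas and Shin \cite{PQS} showed that there are finitely many ergodic measures of relative maximal entropy over an ergodic $\nu$. Allahbakhshi and Quas \cite{AQ} bounded their number by the class degree. Yoo \cite{Yoo} proved the same bound for the relative equilibrium states of any potential with summable variation. Thus in one dimension the phases hidden in a fiber are accounted for by the combinatorics of the code.

We consider the corresponding question on $\Z^d$. Relative equilibrium states are still Gibbs measures on the fibers \cite{BGMT}, but there may be many phases before any conditioning is done. The question is therefore whether conditioning \emph{creates} phases. Let $\hx$ be an ergodic Markov random field, and let $\hy$ be obtained by sending each of its symbols independently through a channel $W$. We assume that some output symbol, called a \emph{blank}, can be produced by every input, and that $W$ is \emph{faithful}, meaning that different input distributions give different output distributions. The pair is \emph{conditionally mixing} if the law of $\hx$ given $\hy$ has trivial tail. When $\hx$ is distributed according to an equilibrium state, this holds exactly when every fiber power of the code $(\hx,\hy)\mapsto\hy$ has only one relative equilibrium state over the law of $\hy$ (Theorem~\ref{thm:equiv}). On a one-dimensional mixing shift of finite type, a long run of blanks is a transition block of depth one for each of these codes, so conditional mixing follows from \cite{Yoo}. For one-dimensional chains on general state spaces see van Handel \cite{vH}.

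Rebeschini and van Handel \cite{RvH} found that $\Z^2$ is different. If the products of neighboring independent signs are observed through weak noise, then conditional mixing fails, because the global sign is undetermined. They conjectured that this cannot happen to a mixing Markov field on $\Z^2$ whose spins are themselves observed through a binary symmetric channel, and they obtained a positive result for monotone fields. In every dimension, an averaging argument gives conclusions of this kind for \emph{almost every} amount of extra side information; see El Alaoui and Montanari \cite{EM}. It says nothing at a first order transition of the inference problem. Such transitions are common in mean field models \cite{MMU}. On lattices they are predicted, by analogy with the random field Ising model, in the theory of glasses \cite{CB}.

We prove that the critical dimension is two.
\begin{itemize}
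\item For $d\le2$, every ergodic Markov field observed through a faithful channel with a blank is conditionally mixing (Theorem~\ref{thm:main2}). No monotonicity or positivity of the field is needed. More generally, if a factor code is applied before the channel, the noisy observation has no more phases than the noiseless one. It follows that the relative equilibrium states above are unique and that $H(\hx_0|\hy)$ is continuous in $W$.
\item For $d\ge3$ these statements fail, even for a field conjugate to a Bernoulli shift (Theorem~\ref{thm:main3}). The conditional law has a continuum of phases. A typical hidden symbol is uniformly distributed given $\hy$, yet it can be recovered with high probability once any positive density of other sites is revealed.
\end{itemize}
The first result proves the conjecture of \cite{RvH} for translation invariant fields. We do not treat fields that are not invariant. The example in the second result uses a large alphabet and a channel with some zero entries, and we do not know whether the binary symmetric channel admits one. To our knowledge such a jump had not been proved for any finite range model on $\Z^d$.

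We now compare the proofs with the earlier ones. In \cite{PQS,AQ,Yoo} two points of a fiber are spliced at random places. A splice has bounded cost, and sparse splices gain more entropy than they lose in energy. On $\Z^d$ a splice around a box $\Lambda$ costs as much as the boundary of $\Lambda$, and this comparison breaks down.

In the plane we splice nothing and perturb the observation instead. The exterior of $\Lambda$ carries $O(|\Lambda|^{1/2})$ information about $\hy_\Lambda$. Blanking $K|\Lambda|^{1/2}$ randomly chosen symbols keeps the law of $\hy_\Lambda$ contiguous to the original one, for any fixed $K$. If there were hidden phases, each blanked symbol would on average remove a fixed amount of information, and for large $K$ more would be removed than was present. The comparison of boundary with fluctuation is that of Aizenman and Wehr \cite{AW}, and the use of a contiguous perturbation is as in Chatterjee \cite{Cha}. These arguments need a nonzero mean response to the disorder, and they give nothing for two phases with the same statistics. The new ingredient is to compare one phase with the Bayesian mixture of all phases. Jensen's inequality then gives the response a strict sign. Faithfulness is used as in \cite{RvH}.

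For $d\ge3$ we observe $m$ random parity checks per site of a field with $m$ independent bits per site. The checks form a random band matrix $M$. The tail determines a bit unless it lies in a finitely supported kernel vector of $M$, and the observation leaves it undetermined unless $M^{\mathsf T}$ has a similar vector. We show that both events are rare by adapting the Peierls argument of Ding and Zhuang \cite{DZ} for the random field Ising model. The new ingredient here is that their sign flip can be replaced by \emph{transposing} $M$ inside a contour, with the rank--nullity theorem supplying the surface tension.

\section{Background}

Measures are probability measures, and invariance refers to the shift action $\sigma$ of $\Z^d$. Distances are measured in the maximum norm. We write $\Lambda_n=[-n,n]^d\cap\Z^d$ and $N(v)=v+\Lambda_1$. Alphabets are finite and logarithms are natural. Random configurations carry a hat, $H$ denotes entropy and $I$ mutual information. For jointly invariant fields we use the standard formulas
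\[
h(\hx|\hy)=h(\hx,\hy)-h(\hy)=\lim_n\frac{H(\hx_{\Lambda_n}|\hy)}{|\Lambda_n|}=H(\hx_0|\hx_{<0},\hy),
\]
where $<$ is the lexicographic order.

An invariant measure on $\cA^{\Z^d}$ is \emph{Markov} if there is $r$ such that, for every finite $\Lambda$, the restrictions $\hx_\Lambda$ and $\hx_{\Lambda^c}$ are conditionally independent given the symbols outside $\Lambda$ within distance $r$ of it. Forbidden patterns are allowed. By the Lanford--Ruelle theorem, every equilibrium state of a locally constant function on a $\Z^d$ shift of finite type is Markov \cite[Chapter 4]{Ru}.

\begin{definition}
A \emph{channel} from $\cC$ to $\cB$ is a stochastic matrix $W$ indexed by $\cC\times\cB$. It is \emph{faithful} if its rows are linearly independent. A symbol $*\in\cB$ is a \emph{blank} if $\delta:=\min_cW(c,*)>0$.
\end{definition}

Erasure channels with erasure probability in $(0,1)$, and binary symmetric channels with error probability in $(0,\frac12)$, are faithful and have a blank. Tensor powers of a faithful channel are faithful.

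\begin{definition}
A \emph{scheme} $(\mu,g,W)$ consists of an ergodic measure $\mu$ on $\cA^{\Z^d}$, a 1-block code $g:\cA\to\cC$ and a channel $W$ from $\cC$ to $\cB$. It is \emph{direct} if $g$ is the identity. We let $\hx$ have law $\mu$ and put $\hz=g(\hx)$. Given $\hx$, the symbols $\hy_v$ are independent with laws $W(\hz_v,\cdot)$. The law of $\hy$ is denoted by $\nu$, and the law of $\hx$ given $\hy=y$ by $\mu_y$.
\end{definition}

Any sliding block code becomes a 1-block code in a higher block presentation, and this recoding preserves the Markov property and the tail. The pair $(\hx,\hy)$ is ergodic, being a factor of the product of $\mu$ with a Bernoulli shift. If $\mu$ is Markov, then $(\hx,\hy)_\Lambda$ and $(\hx,\hy)_{\Lambda^c}$ are conditionally independent given $\hx$ on the shell of width $r$ around $\Lambda$. Hence
\begin{equation}\label{eq:area}
I(\hx_{\Lambda_n};\hx_{\Lambda_n^c})=O(n^{d-1}),\qquad I(\hx_{\Lambda_n};\hx_{\Lambda_n^c}|\hy)=O(n^{d-1}).
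\end{equation}

\begin{definition}
The \emph{number of phases} of a measure on $\cA^{\Z^d}$ is the supremum of the sizes of families of disjoint tail events of positive measure. A scheme is \emph{conditionally mixing} if for every finite $F$, almost surely,
\begin{equation}\label{eq:cm}
\Pr(\hx_F=\cdot\,|\hy,\hx_{\Lambda_n^c})\longrightarrow\Pr(\hx_F=\cdot\,|\hy).
\end{equation}
\end{definition}

By the backward martingale theorem, applied under $\mu_y$, condition \eqref{eq:cm} says that $\mu_y$ has one phase for $\nu$-almost every $y$. Applied under $\Pr$, the same theorem shows that \eqref{eq:cm} is equivalent to the equality, modulo null sets, of $\sigma(\hy)$ and
\[
\cT=\bigcap_n\sigma(\hy,\hx_{\Lambda_n^c}).
\]

\section{Phases and relative equilibrium states}

In this section $d$ is arbitrary. The measure $\mu$ is an ergodic equilibrium state of a locally constant function $V$ on a shift of finite type $X$, and the scheme is direct with $W$ faithful. For $k\ge1$ define a shift of finite type and a function on it by
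\begin{gather*}
X_k=\{(x^1,\dots,x^k,y): x^j\in X,\ W(x^j_v,y_v)>0\text{ for all }j,v\},\\
V_k=\sum_{j=1}^k\bigl(V(x^j)+\log W(x^j_0,y_0)\bigr).
\end{gather*}
A \emph{relative equilibrium state} of $V_k$ over $\nu$ is an invariant measure $\lambda$ on $X_k$ that maximizes $h(\lambda)+\int V_k\,d\lambda$ among those whose last marginal is $\nu$.

\begin{lemma}\label{lem:res}
An invariant measure on $X_k$ is a relative equilibrium state of $V_k$ over $\nu$ if and only if each pair $(\hx^j,\hy)$ has the law of $(\hx,\hy)$ and
$h(\hx^1,\dots,\hx^k|\hy)=k\,h(\hx|\hy)$.
\end{lemma}

\begin{proof}
Let $\lambda$ have last marginal $\nu$. The quantity $h(\hy|\hx^j)+\E\log W(\hx^j_0,\hy_0)$ is minus the mean divergence of the law of $\hy_0$ given $(\hy_{<0},\hx^j)$ from $W(\hx^j_0,\cdot)$. So it is at most $0$, with equality exactly when $\hy$ is the output of the channel with input $\hx^j$. In that case $\hx^j$ has law $\mu$, by faithfulness. Writing $P$ for the pressure of $V$, we obtain
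\[
h(\hx^j,\hy)+\E V_1(\hx^j,\hy)\le P,
\]
with equality exactly when $(\hx^j,\hy)$ has the law of $(\hx,\hy)$. Subadditivity of relative entropy now gives $h(\lambda)+\int V_k\,d\lambda\le kP-(k-1)h(\nu)$, with equality exactly under the stated conditions. The relatively independent joining satisfies them.
\end{proof}

\begin{theorem}\label{thm:equiv}
If the scheme is conditionally mixing, then for every $k$ the relatively independent joining is the only relative equilibrium state of $V_k$ over $\nu$. Otherwise $V_2$ has more than one.
\end{theorem}

\begin{proof}
Assume conditional mixing and take a relative equilibrium state. Let $\hx$ be one of the $k$ hidden coordinates and $\hx'$ the tuple of the others. By Lemma~\ref{lem:res} and subadditivity, $I(\hx_{\Lambda_n};\hx'_{\Lambda_n}|\hy)=o(|\Lambda_n|)$. Given a finite $F$ and $\varepsilon>0$, choose $\Lambda_r\supset F$ with
$H(\hx_F|\hy,\hx_{\Lambda_r^c})\ge H(\hx_F|\hy)-\varepsilon$.
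Place $J\ge c_r|\Lambda_n|$ disjoint translates of $\Lambda_r$ in $\Lambda_n$, and let $F'$ be the union of the corresponding translates of $F$. The chain rule gives
\[
I(\hx_{\Lambda_n};\hx'_{\Lambda_n}|\hy)\ge H(\hx_{F'}|\hy)-H(\hx_{F'}|\hy,\hx'_{\Lambda_n})
\ge J\bigl(I(\hx_F;\hx'_F|\hy)-\varepsilon\bigr).
\]
Hence $I(\hx_F;\hx'_F|\hy)=0$ for all $F$, and the coordinates are independent given $\hy$.

If the scheme is not conditionally mixing, join two copies of $(\hx,\hy)$ relatively independently over the invariant $\sigma$-algebra $\cT$. This differs from the joining over $\sigma(\hy)$, since $\E(\E[f|\cT]^2)>\E(\E[f|\hy]^2)$ for some bounded $f$. It satisfies
\[
I(\hx^1_\Lambda;\hx^2_\Lambda|\hy)\le I(\hx_\Lambda;\cT|\hy)\le I(\hx_\Lambda;\hx_{\Lambda^c}|\hy).
\]
By \eqref{eq:area} and Lemma~\ref{lem:res} it is a relative equilibrium state.
\end{proof}

Let $W_t$ be the channel that gives the output of $W$ and, independently with probability $t$, also reveals the input. Write $\hy^t$ for its output field. The next lemma is a form of the area argument of \cite{MMU,EM}.

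\begin{lemma}\label{lem:pin}
For every $t>0$ we have $H(\hx_0|\hy^t)\le e_\infty:=\sup_nH(\hx_0|\hy,\hx_{\Lambda_n^c})$.
\end{lemma}

\begin{proof}
Let $S$ be an independent Bernoulli subset of $\Z^d$ of density $t$. The function $e(t)=H(\hx_0|\hy,S,\hx_{S\setminus0})$ is nonincreasing and is at least $H(\hx_0|\hy^t)$. For a box $\Lambda$ put $\psi(t)=I(\hx_{S\cap\Lambda};\hx_{\Lambda^c}|\hy,S)$. This is a polynomial in $t$, and
\[
\psi'(t)=\sum_{v\in\Lambda}I(\hx_v;\hx_{\Lambda^c}|\hy,S,\hx_{(S\cap\Lambda)\setminus v})\ge|\Lambda|\,(e(t)-e_\infty).
\]
So $t|\Lambda|(e(t)-e_\infty)\le\psi(t)\le I(\hx_\Lambda;\hx_{\Lambda^c}|\hy)$. The last term is $o(|\Lambda|)$ by \eqref{eq:area}.
\end{proof}

\section{Blanking}

In this section the scheme is arbitrary, except that $W$ has a blank $*$. Fix a box $\Lambda$. Let $\beta_v$ replace $y_v$ by $*$. Let $\Pr_t$ be the law of the pair obtained from $(\hx,\hy)$ by applying $\beta_v$ with probability $t$, independently for each $v\in\Lambda$. For a function $f$ of the pair put
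\[
Df=\sum_{v\in\Lambda}(f\circ\beta_v-f).
\]
Norms and expectations without a subscript refer to $\Pr=\Pr_0$.

\begin{lemma}\label{lem:blank}
For $f\in L^2$ and $0\le t<1$,
\[
|\E_tf|\le e^{t^2|\Lambda|/(2\delta)}\|f\|_2,\qquad \frac{d}{dt}\E_tf=\frac{\E_t(Df)}{1-t}.
\]
\end{lemma}

\begin{proof}
The density of $\Pr_t$ with respect to $\Pr$ is
\[
\prod_{v\in\Lambda}\Bigl(1-t+t\,\frac{1_{\{\hy_v=*\}}}{W(\hz_v,*)}\Bigr).
\]
Given $\hx$ the factors are independent, with mean $1$ and variance at most $t^2/\delta$. The Cauchy--Schwarz inequality gives the first claim. For the second, let each site have its own parameter $t_v$. The expectation is affine in $t_v$, and its value at $t_v=1$ is the expectation of $f\circ\beta_v$. So its partial derivative in $t_v$ is $\E_t(f\circ\beta_v-f)/(1-t)$.
\end{proof}

We apply this to the information that the exterior carries about the observation,
\[
i_\Lambda=\log\frac{\Pr(\hy_\Lambda|\hx_{\Lambda^c})}{\Pr(\hy_\Lambda)}.
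\]
Both probabilities are those of the unperturbed scheme, evaluated at the observed block. The function $i_\Lambda$ is bounded above, and $\E e^{-i_\Lambda}\le1$. Therefore $i_\Lambda\in L^2$ and
\begin{equation}\label{eq:info}
\|i_\Lambda^-\|_2\le2,\qquad \E i_\Lambda=I(\hy_\Lambda;\hx_{\Lambda^c})\le I(\hx_\Lambda;\hx_{\Lambda^c}).
\end{equation}
Define two random probability vectors on $\cB$ by
\[
p(b)=\Pr(\hy_0=b\,|\hy_{\ne0}),\qquad q(b)=\lim_n\Pr(\hy_0=b\,|\hy_{\ne0},\hx_{\Lambda_n^c}).
\]
Thus $q$ is the law of $\hy_0$ given $\bigcap_n\sigma(\hy_{\ne0},\hx_{\Lambda_n^c})$.

\begin{lemma}\label{lem:lln}
There is a constant
\[
\gamma\ge\E\sum_bq(b)\log\frac{q(b)}{p(b)}
\]
such that $|\Lambda_n|^{-1}Di_{\Lambda_n}\to-\gamma$ in $L^2$.
\end{lemma}

\begin{proof}
For a finite set $F\ni0$ put
\begin{gather*}
p_F(b)=\Pr(\hy_0=b\,|\hy_{F\setminus0}),\qquad q_F(b)=\Pr(\hy_0=b\,|\hy_{\ne0},\hx_{F^c}),\\
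\varphi_F=\log\frac{q_F(*)}{p_F(*)}-\log\frac{q_F(\hy_0)}{p_F(\hy_0)}.
\end{gather*}
Define $\varphi$ in the same way from $p$ and $q$. Given $\hx_{F^c}$, the symbols $\hy_{F^c}$ are independent of $\hy_F$, so they can be dropped from the conditioning in $q_F$. It follows that
\[
Di_\Lambda=\sum_{v\in\Lambda}\varphi_{\Lambda-v}\circ\sigma^v.
\]

If $F\supset\Lambda_r$, the $\sigma$-algebra defining $p_F$ lies between those defining $p_{\Lambda_r}$ and $p$, and similarly for $q_F$. By the martingale theorems, $p_F\to p$ and $q_F\to q$ in $L^2$ as $r\to\infty$, uniformly over $F\supset\Lambda_r$. Each of these conditional laws $\rho$ satisfies $\rho(*)\ge\delta$ and $\Pr(\rho(\hy_0)\le e^{-s})\le|\cB|e^{-s}$. Hence the $\varphi_F$ converge to $\varphi$ in probability and are bounded in $L^4$. This gives
\[
\lim_{r\to\infty}\ \sup_{F\supset\Lambda_r}\|\varphi_F-\varphi\|_2=0.
\]
The mean ergodic theorem now proves the convergence, with $\gamma=-\E\varphi$.

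Since $\E[q(*)|\hy_{\ne0}]=p(*)$, Jensen's inequality gives $\E\log(q(*)/p(*))\le0$. The expectation of $\log(q(\hy_0)/p(\hy_0))$ is the mean divergence in the statement.
\end{proof}

\begin{theorem}\label{thm:site}
If $I(\hx_{\Lambda_n};\hx_{\Lambda_n^c})\le C|\Lambda_n|^{1/2}$ for infinitely many $n$, then $q=p$ almost surely.
\end{theorem}

\begin{proof}
Fix $K>0$. Let $\Lambda=\Lambda_n$ run through the given boxes and put $t=K|\Lambda|^{-1/2}$. Apply the first part of Lemma~\ref{lem:blank} to $|\Lambda|^{-1}Di_\Lambda+\gamma$. By Lemma~\ref{lem:lln} we get $\E_sDi_\Lambda=(-\gamma+o(1))|\Lambda|$, uniformly for $s\le t$. Integrating the second part and using \eqref{eq:info},
\[
\E_ti_\Lambda\le(C-K\gamma+o(1))\,|\Lambda|^{1/2}.
\]
On the other hand, the first part and \eqref{eq:info} give
\[
\E_ti_\Lambda\ge-\E_ti_\Lambda^-\ge-2e^{K^2/(2\delta)}.
\]
So $K\gamma\le C$. As $K$ is arbitrary, $\gamma\le0$, and the divergence in Lemma~\ref{lem:lln} vanishes.
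\end{proof}

\section{Contours}

In this section and the next, $d\ge3$, and the positive constants $c,C,C_1$ depend only on $d$. Call two sites \emph{linked} if their distance is $1$ or $2$. An \emph{island} is a finite set $A\supset N(0)$ such that $A$ and $A^c$ are both connected by links. For any set $B$ write $B^\circ=\{v:N(v)\subset B\}$. For an island $A$ put
\[
\partial A=A\setminus A^\circ,\qquad R(A)=(A^\circ)^\circ,\qquad E(A)=A\setminus R(A).
\]
So $E(A)$ is the set of sites of $A$ that are linked to $A^c$. The lemmas of this section are versions, for islands, of results of Tim\'ar \cite{Ti}, and of Chalker \cite{Chal} and Fisher, Fr\"ohlich and Spencer \cite{FFS}. We include their proofs.

\begin{lemma}\label{lem:tour}
Let $A$ be an island with $|\partial A|=b$. Then $b\ge9$, and some sequence of sites starting at $0$ and visiting all of $\partial A$ has total $\ell^1$ length at most $Cb$.
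\end{lemma}

\begin{proof}
Each of the $3^{d-1}$ lines through $N(0)$ parallel to the first axis meets $\partial A$, so $b\ge9$.

Modulo $2$, every cycle of links is a sum of triangles of links. Indeed, triangles reduce a link to a nearest neighbor path, and a unit square is a sum of two triangles. Suppose the links between $A$ and $A^c$ split into two nonempty classes with no triangle meeting both. Then every triangle, and hence every cycle, contains an even number of links of the first class. But $A$ and $A^c$ are connected, so some cycle contains exactly one link of each class. This contradiction shows that $E(A)$ is connected by links.

Every site of $E(A)$ is within distance $1$ of $\partial A$, so $\partial A$ is connected by steps of length at most $4$. It meets both halves of the first axis, so it has a point within distance $4b$ of $0$. Go to that point and walk around a spanning tree.
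\end{proof}

Let $A_k$ be the union of the dyadic cubes of side $2^k$ in which $A$ has density greater than $\frac12$. Thus $A_0=A$.

\begin{lemma}\label{lem:coarse}
There is $C_1\ge1$ such that the following holds with $J_k=C_1b\,2^{-k(d-1)}$. For every island with $|\partial A|=b$ we have $|A_k\triangle A_{k+1}|\le C2^kb$, and $A_k=\emptyset$ if $J_k<1$. If $J_k\ge1$, these islands give rise to at most $\exp(C(k+1)J_k)$ different sets $A_k$. In particular there are at most $e^{Cb}$ such islands.
\end{lemma}

\begin{proof}
Let $Q$ be a cube of side $2^k$ or the union of two such cubes sharing a face. Let $e(Q)$ count the nearest neighbor edges in $Q$ between $A$ and $A^c$. Join each pair of points of $Q$ by changing one coordinate at a time. Each edge is used by at most $C2^k|Q|$ of these paths, so
\[
\min(|Q\cap A|,|Q\setminus A|)\le C2^ke(Q).
\]
There are at most $2db$ edges between $A$ and $A^c$. Summing over dyadic cubes gives $|A\triangle A_k|\le C2^kb$, and the first claim follows.

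If exactly one of two adjacent dyadic cubes lies in $A_k$, their union $Q$ has $e(Q)\ge c2^{k(d-1)}$. So for a suitable $C_1$ there are at most $J_k$ such pairs. These pairs determine the finite set $A_k$, which is empty if there are none. Each pair is specified by a point of $\partial A$ in it and one of $2d$ directions. List these points in the order given by Lemma~\ref{lem:tour}, repeating the last one to obtain $j=\lfloor J_k\rfloor$ entries. The number of lists is at most
\[
(2d)^j\,2^{dj}\binom{\lceil Cb\rceil+dj}{dj}\le\exp(C'(k+1)J_k),
\]
with $C'$ depending only on $d$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $G_A$ be random variables indexed by the finite subsets of $\Z^d$, with $G_\emptyset=0$. Suppose that for all $A\ne A'$ and $t>0$,
\[
\Pr(|G_A-G_{A'}|>t)\le4\exp\Bigl(-\frac{t^2}{s|A\triangle A'|}\Bigr).
\]
If $\theta>0$ and $\theta^2\ge Cs$, then
$\Pr(G_A>\theta|\partial A|\text{ for some island }A)\le e^{-c\theta^2/s}$.
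\end{lemma}

\begin{proof}
Fix $b$. If $|\partial A|=b$, then $G_A=\sum_k(G_{A_k}-G_{A_{k+1}})$, summed over those $k$ with $J_k\ge1$. If $G_A>\theta b$, the $k$th term exceeds $\theta b/(2(k+1)^2)$ for some $k$. For a given pair $(A_k,A_{k+1})$ this has probability at most
\[
4\exp\bigl(-c(\theta^2/s)\,b\,2^{-k}(k+1)^{-4}\bigr).
\]
Since $d\ge3$, the number of pairs is at most $\exp(C(k+1)\,b\,4^{-k})$. When $\theta^2/s$ is large, this factor is absorbed by halving $c$. Also $J_k\ge1$ implies $4^k\le C_1b$. So there are $O(\log b)$ values of $k$, and for each of them $b\,2^{-k}(k+1)^{-4}\ge cb^{1/3}$. Summing over $k$ and over $b\ge9$ proves the lemma.
\end{proof}

\section{Random band matrices}

Let $M=(M_{vw})_{v,w\in\Z^d}$, where the blocks $M_{vw}$ with $w\in N(v)$ are independent uniformly distributed $m\times m$ matrices over $\F_2$, and all other blocks are zero. It acts on $(\F_2^m)^{\Z^d}$ by $(Mu)_v=\sum_wM_{vw}u_w$. Its transpose has the same law. For a finite set $B$, let $\kappa(M,B)$ be the dimension of the space of solutions of $Mu=0$ supported in $B$.

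Say that the blocks $M_{vw}$ and $M_{wv}$ \emph{belong} to the lexicographically smaller of $v$ and $w$. Each site has $3^d$ random blocks belonging to it. For a finite set $A$, let $\tau_AM$ agree with $M^{\mathsf T}$ in the blocks belonging to sites of $A$, and with $M$ elsewhere. The maps $\tau_A$ preserve the law of $M$, and $\tau_A\tau_{A'}=\tau_{A\triangle A'}$.

\begin{lemma}\label{lem:conc}
For every box $\Lambda$ and all large $m$ (independently of $\Lambda$), with probability at least $1-e^{-cm}$,
\begin{equation}\label{eq:good}
\kappa(\tau_AM,\Lambda)-\kappa(M,\Lambda)\le\tfrac12m|\partial A|\quad\text{for every island }A.
\end{equation}
\end{lemma}

\begin{proof}
Let $G_A$ be the left side and put $B=A\triangle A'$. Then $G_A-G_{A'}$ has the law of $G_B$. Condition on the blocks that do not belong to sites of $B$. The remaining blocks have $3^dm|B|$ independent rows, and changing one of them changes $\kappa(M,\Lambda)$ by at most $1$. By the bounded differences inequality \cite{McD}, $\kappa(M,\Lambda)$ is farther than $t/2$ from its conditional mean with probability at most
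\[
2\exp\bigl(-t^2/(2\cdot3^dm|B|)\bigr).
\]
The variable $\kappa(\tau_BM,\Lambda)$ has the same conditional law. So Lemma~\ref{lem:chain} applies with $s=2\cdot3^dm$ and $\theta=m/2$.
\end{proof}

Fix a site $o$. The equation at $o$ will be ignored. For an island $A$, let $n(A)$ be the number of vectors $u$ supported in $A^\circ$ such that $(Mu)_v=0$ for all $v\in A\setminus\{o\}$, and such that $u$ is not identically zero on $N(v)$ for any $v\in E(A)$.

\begin{lemma}\label{lem:tension}
$\E\bigl[n(A)\,2^{-\kappa(M^{\mathsf T},R(A))}\bigr]\le2^{m-m|\partial A|}$.
\end{lemma}

\begin{proof}
Write $R=R(A)$ and $E=E(A)$, and condition on the rows of $M$ at the sites of $R$. All their nonzero entries lie in columns at sites of $A^\circ$. So the submatrix with rows $R$ and columns $A^\circ$ has left kernel of dimension $\kappa(M^{\mathsf T},R)$. By the rank--nullity theorem its right kernel has dimension
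\[
m(|A^\circ|-|R|)+\kappa(M^{\mathsf T},R).
\]
If $u$ is a fixed vector that is nonzero somewhere on $N(v)$ for each $v\in E$, then the vectors $(Mu)_v$, $v\in E$, are conditionally independent and uniform. They all vanish with probability $2^{-m|E|}$. Ignoring the equation at $o$ multiplies the resulting bound by at most $2^m$, whether $o\in R$ or $o\in E$. Finally, $|A^\circ|-|R|-|E|=-|\partial A|$.
\end{proof}

\begin{theorem}\label{thm:band}
For all large $m$ and every site $o$, the probability that some finitely supported $u$ satisfies $u_0\ne0$ and $(Mu)_v=0$ for all $v\ne o$ is at most $e^{-cm}$.
\end{theorem}

\begin{proof}
It is enough to prove this for vectors supported in a box $\Lambda$, with a bound independent of $\Lambda$. Let $L$ be the space of vectors supported in $\Lambda$ that solve the equations at all $v\ne o$. Then $|L|\ge2^{\kappa(M,\Lambda)}$. Let $\rho$ be the proportion of $u\in L$ with $u_0\ne0$. Either $\rho=0$ or $\rho\ge\frac12$.

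We attach an island to each such $u$. Let $T$ be the union of the cubes $N(v)$ with $u_v\ne0$, and let $T_0$ be the link component of $T$ that contains $0$. Let $A$ be the complement of the infinite link component of $T_0^c$. Then $A$ is an island, $E(A)\subset T_0$, and $A^\circ\subset\Lambda$. A cube $N(v)$ with $u_v\ne0$ cannot meet both $A$ and $A^c$: it would then meet $E(A)$, and so lie in $T_0\subset A$. Hence $u=u'+u''$, with $u'$ supported in $A^\circ$ and $u''$ supported in $\Lambda\cap(A^c)^\circ$.

No equation involves both parts. So $u'$ is counted by $n(A)$, and $u''$ solves the equations at all $v\ne o$. The number of $u$ with island $A$ is therefore at most
\[
n(A)\,2^{m+\kappa(M,\Lambda\cap(A^c)^\circ)}.
\]
The matrix $\tau_AM$ acts as $M^{\mathsf T}$ on vectors supported in $R(A)$, and as $M$ on vectors supported in $(A^c)^\circ$. Thus
\[
\kappa(\tau_AM,\Lambda)\ge\kappa(M^{\mathsf T},R(A))+\kappa(M,\Lambda\cap(A^c)^\circ).
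\]
On the event \eqref{eq:good} these estimates give
\[
\rho\le\sum_A n(A)\,2^{-\kappa(M^{\mathsf T},R(A))}\,2^{m+m|\partial A|/2}.
\]
By Lemmas~\ref{lem:tension}, \ref{lem:tour} and \ref{lem:coarse}, the expectation of the right side is at most
\[
\sum_{b\ge9}e^{Cb}\,2^{2m-mb/2}\le\sum_{b\ge9}e^{Cb}\,2^{-mb/4}.
\]
This is exponentially small in $m$. Markov's inequality and Lemma~\ref{lem:conc} now bound $\Pr(\rho\ge\frac12)$ as required.
\end{proof}

\section{Proof of the main theorems}

\begin{lemma}\label{lem:multi}
Under the hypotheses of Theorem~\ref{thm:site}, for every finite $F$, almost surely
\[
\Pr(\hy_F=\cdot\,|\hy_{F^c},\hx_{\Lambda_n^c})\longrightarrow\Pr(\hy_F=\cdot\,|\hy_{F^c}).
\]
\end{lemma}

\begin{proof}
Let $Q$ be the limit of the left side and $P$ the right side. Then $Q$ is the law of $\hy_F$ given $\bigcap_n\sigma(\hy_{F^c},\hx_{\Lambda_n^c})$, and both are measurable with respect to this $\sigma$-algebra. For $w\in\cB^F$ and $v\in F$, let $w^v$ be $w$ with a blank written at $v$. We have
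\begin{equation}\label{eq:safe}
P(w^v)\ge\delta P(w),\qquad Q(w^v)\ge\delta Q(w).
\end{equation}
Theorem~\ref{thm:site}, translated to $v$, says that $P$ and $Q$ almost surely give the same conditional law at $v$, given the values $\hy_{F\setminus v}$. Since $Q$ is the conditional law of $\hy_F$, the same holds given any values of positive $Q$-probability. Together with \eqref{eq:safe}, this shows that almost surely
\[
Q(w)P(w^v)=P(w)Q(w^v)\quad\text{for all }w\text{ and }v.
\]
The all blank block has positive probability under both laws. Let $a$ be the ratio of its $Q$-probability to its $P$-probability. We show $Q(w)=aP(w)$ by induction on the number of nonblank symbols of $w$. Choose a nonblank position $v$. If $P(w^v)>0$, use the last display. If $P(w^v)=0$, then $Q(w^v)=0$ by induction, and $P(w)=Q(w)=0$ by \eqref{eq:safe}. Summing over $w$ gives $a=1$.
\end{proof}

\begin{theorem}\label{thm:main2}
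Let $d\le2$. Let $(\mu,g,W)$ be a scheme in which $\mu$ is Markov and $W$ is faithful and has a blank. Then for $\nu$-almost every $y$, the field $\hz$ is independent of the tail of $\hx$ under $\mu_y$. If the law of $\hx$ given $\hz$ has at most $k$ phases almost surely, then so does the law of $\hx$ given $\hy$. In particular, every such direct scheme is conditionally mixing.
\end{theorem}

\begin{proof}
By \eqref{eq:area} and $d\le2$, Lemma~\ref{lem:multi} applies. Under either conditioning in that lemma, the law of $\hy_F$ is the image of the law of $\hz_F$ under $W^{\otimes F}$. This linear map is injective, so almost surely
\[
\Pr(\hz_F=\cdot\,|\hy_{F^c},\hx_{\Lambda_n^c})\longrightarrow\Pr(\hz_F=\cdot\,|\hy_{F^c}).
\]
Conditioning on $\hy_F$ as well multiplies both sides by $\prod_{v\in F}W(\,\cdot\,,\hy_v)$ and normalizes them. The normalizing constant on the right is almost surely positive. Hence
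\[
\Pr(\hz_F=\cdot\,|\hy,\hx_{\Lambda_n^c})\longrightarrow\Pr(\hz_F=\cdot\,|\hy).
\]
The backward martingale theorem under $\mu_y$ gives the first assertion.

Let $\mu^z$ be the law of $\hx$ given $\hz=z$. Since $\hx$ and $\hy$ are independent given $\hz$, for almost every $y$ the measures $\mu^z$ also disintegrate $\mu_y$ over $\hz$. For each tail event $B$, the first assertion then gives $\mu^z(B)=\mu_y(B)$ for $g\mu_y$-almost every $z$. So $k+1$ disjoint tail events of positive $\mu_y$-measure have positive $\mu^z$-measure for $g\mu_y$-almost every $z$. This proves the second assertion. In a direct scheme $\mu^z$ is a point mass.
\end{proof}

The bound applies in particular when the code is at most $k$-to-one. For the products of neighboring signs it gives at most two phases at every noise level in $(0,\frac12)$, so it is attained by the example of \cite{RvH}. The proof used the Markov property only through the hypothesis of Theorem~\ref{thm:site}.

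\begin{corollary}\label{cor:unique}
Let $d\le2$, let $\mu$ be an ergodic equilibrium state of a locally constant $V$ on a shift of finite type, and observe it directly through a faithful channel with a blank. Then for every $k$ there is exactly one relative equilibrium state of $V_k$ over $\nu$.
\end{corollary}

\begin{proof}
Combine Theorems~\ref{thm:main2} and \ref{thm:equiv}.
\end{proof}

\begin{corollary}\label{cor:cont}
Let $d\le2$ and let $\mu$ be an ergodic Markov measure, observed directly. As a function of the channel, $H(\hx_0|\hy)$ is continuous at every faithful channel with a blank.
\end{corollary}

\begin{proof}
For every channel, $H(\hx_0|\hy,\hx_{\Lambda_n^c})\le H(\hx_0|\hy)\le H(\hx_0|\hy_{\Lambda_n})$. By the Markov property both bounds involve only finitely many symbols, so they are continuous in $W$. At a faithful channel with a blank they have the same limit, by Theorem~\ref{thm:main2}.
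\end{proof}

We turn to the example, which is defined in every dimension. Let $\hu$ be a field of independent uniform elements of $\F_2^m$ and put $\hx_v=\hu_{N(v)}$. The law $\mu$ of $\hx$ is the measure of maximal entropy of a higher block presentation of a full shift, so it is Markov and finitely dependent. On input $a\in\F_2^{3^dm}$, the channel $W$ chooses a uniform $m\times3^dm$ matrix $S$ and outputs $(S,Sa)$. Thus
\[
\hy=(M,M\hu),
\]
where $M$ is the random band matrix and is independent of $\hu$. The symbol $(0,0)$ is a blank. For each linear form $\ell$, the output law determines the law of $\ell(a)$, as one sees by taking $S$ with first row $\ell$. So it determines the Fourier transform of the input law, and $W$ is faithful. We call this direct scheme the \emph{parity scheme}.

Let $K(M)$ be the kernel of $M$, a compact group, and let $K_f(M)$ consist of its finitely supported elements. Annihilators are taken in the space of linear forms in finitely many coordinates. By duality, $K(M)^\perp$ is the span of the rows of $M$. Put
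\[
r(M)=\dim\bigl(K_f(M)^\perp/K(M)^\perp\bigr).
\]
Given $\hy$, the field $\hu$ is Haar distributed on a coset of $K(M)$. On this coset a form in $K_f(M)^\perp$ is a function of the coordinates outside any box, so it agrees almost surely with a tail function. Forms that are linearly independent modulo $K(M)^\perp$ are independent fair bits. Therefore
\begin{equation}\label{eq:bits}
\text{the tail of $\mu_y$ contains $r(M)$ independent fair bits.}
\end{equation}

\begin{theorem}\label{thm:main3}
Let $d\ge3$ and $\varepsilon>0$. For all large $m$ the parity scheme has the following properties.
\begin{enumerate}
\item Outside an event of probability at most $\varepsilon$ that depends only on $M$, the symbol $\hu_0$ is uniformly distributed given $\hy$, and for every $n$ it is determined by $\hy$ and $\hx_{\Lambda_n^c}$.
\item For $\nu$-almost every $y$, the tail of $\mu_y$ is nonatomic.
\item For $V=0$, the function $V_2$ has more than one ergodic relative equilibrium state over $\nu$.
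\item $H(\hx_0|\hy)\ge(1-\varepsilon)m\log2$, while $H(\hx_0|\hy^t)\le\varepsilon$ for every $t>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Given $\hy$ and $\hx_{\Lambda_n^c}$, the field $\hu$ is known up to an element of $K_f(M)$. By Theorem~\ref{thm:band}, with probability at least $1-e^{-cm}$ all such elements vanish at $0$.

The symbol $\hu_0$ is uniform given $\hy$ unless some nonzero form in $u_0$ lies in $K(M)^\perp$. In that case there is a finitely supported $a$ such that $M^{\mathsf T}a$ is nonzero at $0$ and zero elsewhere. Such an $a$ is nonzero at some site of $N(0)$. By Theorem~\ref{thm:band}, applied to translates of $M^{\mathsf T}$, this has probability at most $3^de^{-cm}$.

(2) By ergodicity, $r(M)$ is almost surely equal to a constant $r\le\infty$. Let $\ell$ be the first coordinate of $u_0$. Let $M'$ be $M$ with the $m$ rows at $0$ set to zero, and let $M''$ be $M'$ with one of these rows replaced by $\ell$. The laws of $M'$ and $M''$ are absolutely continuous with respect to that of $M$. Hence $r(M')=r(M'')=r$ almost surely.

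By Theorem~\ref{thm:band} with $o=0$, and by the proof of (1), with positive probability we have both $\ell\in K_f(M')^\perp$ and $\ell\notin K(M)^\perp$. Note that $K(M)^\perp\supset K(M')^\perp$. On this event $K_f(M'')=K_f(M')$, while $K(M'')^\perp$ contains $K(M')^\perp$ with codimension one. So $r=r+1$, which means $r=\infty$. Now apply \eqref{eq:bits}.

(3) By (2) and Theorem~\ref{thm:equiv} there is more than one relative equilibrium state. Since $\nu$ is ergodic, almost all their ergodic components are again relative equilibrium states over $\nu$.

(4) The first inequality follows from (1). The proof of (1), applied to the $3^d$ sites of $N(0)$, gives $H(\hx_0|\hy,\hx_{\Lambda_n^c})\le3^dme^{-cm}\log2$ for all $n$. Lemma~\ref{lem:pin} gives the second inequality.
\end{proof}

The channel $W_0$ is faithful and has a blank, and $W_t\to W_0$ as $t\to0$. So Theorem~\ref{thm:main2} and both of its corollaries are false in every dimension $d\ge3$. The two main theorems together give a dichotomy for the band matrices themselves.

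\begin{corollary}
If $d\le2$, then for every $m$ the finitely supported solutions of $Mu=0$ are almost surely dense in the space of all solutions. If $d\ge3$ and $m$ is large, their closure almost surely has infinite codimension.
\end{corollary}

\begin{proof}
By duality the codimension is finite exactly when $r(M)$ is, and then they are equal. For $d\le2$ we have $r(M)=0$ by \eqref{eq:bits} and Theorem~\ref{thm:main2}. For $d\ge3$ we showed above that $r(M)=\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. \textbf{130} (1990), 489--528.

\bibitem{AQ} M. Allahbakhshi and A. Quas, \emph{Class degree and relative maximal entropy}, Trans. Amer. Math. Soc. \textbf{365} (2013), 1347--1368.

\bibitem{BGMT} S. Barbieri, R. G\'omez, B. Marcus and S. Taati, \emph{Equivalence of relative Gibbs and relative equilibrium measures for actions of countable amenable groups}, Nonlinearity \textbf{33} (2020), 2409--2454.

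\bibitem{CB} C. Cammarota and G. Biroli, \emph{Ideal glass transitions by random pinning}, Proc. Natl. Acad. Sci. USA \textbf{109} (2012), 8850--8855.

\bibitem{Chal} J. T. Chalker, \emph{On the lower critical dimensionality of the Ising model in a random field}, J. Phys. C \textbf{16} (1983), 6615--6622.

\bibitem{Cha} S. Chatterjee, \emph{A general method for lower bounds on fluctuations of random variables}, Ann. Probab. \textbf{47} (2019), 2140--2171.

\bibitem{DZ} J. Ding and Z. Zhuang, \emph{Long range order for random field Ising and Potts models}, Comm. Pure Appl. Math. \textbf{77} (2024), 37--51.

\bibitem{EM} A. El Alaoui and A. Montanari, \emph{On the computational tractability of statistical estimation on amenable graphs}, Probab. Theory Related Fields \textbf{181} (2021), 815--864.

\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich and T. Spencer, \emph{The Ising model in a random magnetic field}, J. Statist. Phys. \textbf{34} (1984), 863--870.

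\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, Cambridge Univ. Press, 148--188.

\bibitem{MMU} C. M\'easson, A. Montanari and R. Urbanke, \emph{Maxwell construction: the hidden bridge between iterative and maximum a posteriori decoding}, IEEE Trans. Inform. Theory \textbf{54} (2008), 5277--5307.

\bibitem{PQS} K. Petersen, A. Quas and S. Shin, \emph{Measures of maximal relative entropy}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 207--223.

\bibitem{RvH} P. Rebeschini and R. van Handel, \emph{Phase transitions in nonlinear filtering}, Electron. J. Probab. \textbf{20} (2015), no.~7.

\bibitem{Ru} D. Ruelle, \emph{Thermodynamic formalism}, 2nd ed., Cambridge Univ. Press, 2004.

\bibitem{Ti} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. \textbf{141} (2013), 475--480.

\bibitem{vH} R. van Handel, \emph{The stability of conditional Markov processes and Markov chains in random environments}, Ann. Probab. \textbf{37} (2009), 1876--1925.

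\bibitem{Yoo} J. Yoo, \emph{Relative equilibrium states and class degree}, arXiv preprint, November 2014. Published version with M. Allahbakhshi and J. Antonioli, Ergodic Theory Dynam. Systems \textbf{39} (2019), 865--888.

\end{thebibliography}

\end{document}
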